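# Quasi-multiplicativity and hyperscaling for loop percolation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study percolation on $\mathbb Z^3$ generated by a random walk loop soup of intensity $\alpha>0$ together with Bernoulli bonds of parameter $p\ge0$. This family contains the loop percolation of Le Jan and Lemaire, as well as Bernoulli percolation perturbed by an arbitrarily sparse soup. No exact solution is known at its critical points.

For every $\alpha>0$, uniformly in $p$, we prove the quasi-multiplicativity inequality that Basu and Sapozhnikov conjectured for $\alpha=0$. At every critical point we prove that annulus crossing probabilities stay bounded away from $0$ and $1$, that the hyperscaling relations hold up to constant factors, and that the incipient infinite cluster exists. In dimension three, such results were known for the critical metric graph loop soup, through its coupling with the Gaussian free field. We replace that coupling by an estimate which holds in an arbitrary environment: a cluster crossing an annulus almost always contains a macroscopic loop of macroscopic capacity.

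## 1. Introduction

This paper concerns critical percolation in three dimensions in the absence of an exact solution. We begin with the model. Let $|\cdot|$ be the supremum norm on $\mathbb Z^3$, and set $B_x(r):=\{y:|y-x|\le r\}$ and $\partial B_x(r):=\{y:|y-x|=r\}$. We omit the subscript when $x=0$. A *loop* of length $n\ge2$ is a nearest-neighbor path $\ell=(\ell_0,\dots,\ell_n)$ with $\ell_n=\ell_0$. Its *root* is $\ell_0$ and its mass is $\mu(\ell):=6^{-n}/n$.

For $\alpha>0$ and $p\in[0,1)$, the measure $\mathbb P=\mathbb P_{\alpha,p}$ is sampled in two steps.

1. Take a Poisson process of loops with intensity $\alpha\mu$, and open every edge traversed by one of them.
2. Independently, open each edge with probability $p$.

The case $p=0$ is the loop percolation of [LJL], which has a critical intensity $\alpha_c\in(0,\infty)$ by [CS]. The excluded endpoint $\alpha=0$ is Bernoulli percolation. Superpositions of the two also appear in [BDKM].

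Write $\mathcal C(0)$ for the open cluster of the origin, and define
$$\theta:=\mathbb P(0\leftrightarrow\infty),\qquad \pi(N):=\mathbb P(0\leftrightarrow\partial B(N)),\qquad \rho(n,N):=\mathbb P(B(n)\leftrightarrow\partial B(N)).$$
We call $(\alpha,p)$ *critical* if it lies on the boundary of $\{\theta>0\}$. Examples are $(\alpha_c,0)$ and, for $0<\alpha<\alpha_c$, the point $(\alpha,p_c(\alpha))$, where $p_c(\alpha):=\inf\{p:\theta>0\}$.

This model has a well understood relative. The loop soup of intensity $\frac12$ on the metric graph is critical, and its clusters are the sign clusters of the Gaussian free field [Lu]. Through this coupling, the order of its one-arm probability was found in [CD1, DPR]. Cai and Ding then established quasi-multiplicativity [CD2], the incipient infinite cluster [CD3] and the scaling limit [CD4].

Much less is known without the coupling. For $p=0$, Chang and Sapozhnikov [CS] proved $\pi(N)\ge cN^{-1+c}$, together with a polynomial upper bound below an auxiliary threshold. The supercritical phase was studied in [Ch], and the Brownian loop soup in $\mathbb R^3$ in [JL, Ga].

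The closest work to ours is that of Gao [Ga]. He shows that, conditionally on the one-arm event, the cluster has macroscopic capacity with positive probability. For the Brownian soup he deduces one-arm quasi-multiplicativity. His argument requires that small loops alone be unlikely to cross an annulus, and he leaves open whether this holds at criticality. For Bernoulli percolation, $\theta(p_c)=0$ was recently proved in [OA], following the reduction in [KN]. Hyperscaling for certain long-range percolation models was proved in [Hu].

**Statements about constants.** Fix $\alpha_0\in(0,1)$, as small as desired, and assume $\alpha_0<\alpha<1/\alpha_0$. The positive constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $\alpha_0$. In particular they do not depend on $p$. Numbered constants are fixed throughout.

### 1.1. Quasi-multiplicativity

Basu and Sapozhnikov [BS] conjectured the following inequality for critical and slightly supercritical Bernoulli percolation in dimensions $3$, $4$ and $5$. We prove it in dimension three after the addition of any positive intensity of loops.

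**Theorem 1.1.** *For all $N\ge1$, $Z\supset B(4N)\setminus B(N)$, $X\subset Z\cap B(N)$ and $Y\subset Z\setminus B(4N)$,*
$$\mathbb P(X\leftrightarrow Y\text{ in }Z)\gtrsim\mathbb P(X\leftrightarrow\partial B(2N)\text{ in }Z)\,\mathbb P(Y\leftrightarrow\partial B(2N)\text{ in }Z).\tag{1.1}$$
*If $Z=\mathbb Z^3$ and $Y\subset B(8N)^c$, the two sides are of the same order.*

**Remark 1.2** (scope). Inequality (1.1) also holds with zero boundary conditions as in [CD2], that is, when loops leaving $Z$ are deleted (Proposition 4.1). Our constants degenerate as $\alpha\downarrow0$, so we do not prove the conjecture for Bernoulli percolation itself. The method does not cover dimensions $4$ and $5$.

### 1.2. Crossing probabilities and hyperscaling

For a small constant $\kappa>0$, fixed in Proposition 5.1, define the correlation length
$$L:=\inf\{N\ge1:\rho(N,2N)>1-\kappa\}.$$

**Theorem 1.3.** *The set $\{\theta>0\}$ is open and equals $\{L<\infty\}$. Hence at every critical point $\theta=0$ and*
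$$c\le\rho(N,2N)\le1-\kappa\qquad\text{for all }N\ge1.$$
*For all parameters and all $1\le n\le N\le L$,*
$$(n/N)^{1-c}\lesssim\rho(n,N)\lesssim(n/N)^{c}.\tag{1.2}$$
*If $L<\infty$, then $\theta\asymp\pi(L)$.*

In particular, the auxiliary threshold $\alpha_1$ of [CS] equals $\alpha_c$ in dimension three.

**Theorem 1.4.** *The following hold for all parameters and all $N\ge1$.*

1. *The number of clusters joining $B(N)$ to $\partial B(2N)$ is at least $k$ with probability at most $Ce^{-ck^{1/3}}$.*
2. *For $x\ne0$ we have $\mathbb P(0\leftrightarrow x)\asymp\pi(|x|)^2$. More generally, for $X\subset B(N)$ and $|x|\ge16N$,*
$$\mathbb P(X\leftrightarrow x)\asymp\mathbb P(X\leftrightarrow\partial B(|x|))\,\pi(|x|).$$
3. *With $V(N):=N^3\pi(N)$ and the maximum taken over all clusters,*
$$\mathbb E\max_{\mathcal C}|\mathcal C\cap B(N)|\asymp V(N),\qquad \mathbb P(|\mathcal C(0)|\ge V(N))\asymp\pi(N).$$

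At a critical point, consider the exponents defined by
$$\pi(N)=N^{-\lambda+o(1)},\qquad \mathbb P(0\leftrightarrow x)=|x|^{-1-\eta+o(1)},\qquad \mathbb P(|\mathcal C(0)|\ge n)=n^{-1/\delta+o(1)}.$$
We do not prove that they exist. Theorems 1.3 and 1.4 show that if one exists then all three do, and that
$$1+\eta=2\lambda,\qquad 2-\eta=3\,\frac{\delta-1}{\delta+1},\qquad 0<\lambda<1,\qquad \delta>2.$$
Thus hyperscaling holds and the mean-field value $\delta=2$ is excluded.

### 1.3. The incipient infinite cluster

**Theorem 1.5.** *Suppose that $\theta(\alpha,p)=0$. For every event $\mathsf E$ depending on finitely many edges, the limits*
$$\lim_{N\to\infty}\mathbb P(\mathsf E\mid0\leftrightarrow\partial B(N))\qquad\text{and}\qquad\lim_{|x|\to\infty}\mathbb P(\mathsf E\mid0\leftrightarrow x)$$
*exist and coincide. If $(\alpha,p)$ is critical, they also equal the limit of $\mathbb P_{\alpha',p'}(\mathsf E\mid0\leftrightarrow\infty)$ as $(\alpha',p')\to(\alpha,p)$ within $\{\theta>0\}$.*

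### 1.4. Intuition behind the proofs

Two nearby clusters with macroscopic capacity are joined by a macroscopic loop with positive probability. This route to quasi-multiplicativity is suggested in [CD2, Section 1.4] and is followed in [Ga]. The obstacle is that a crossing cluster could be as thin as a line, in which case a macroscopic loop meets it with probability only of order $1/\log N$.

Our main step shows that a cluster cannot remain thin, whatever the other edges do. In three dimensions, a loop of size $r'$ is met by a loop of size $r\ge r'$ at rate $r'/r$, and a crossing of length $r$ has room for $r/r'$ smaller loops. So every smaller scale contributes the same amount to the rate at which the cluster acquires loops of size $r$. Summing over enough scales compensates for a small $\alpha$.

The cluster depends on the very loops it acquires, and might seem able to avoid them. We remove this dependence by attaching an exponential clock to each dyadic layer of the annulus. A crossing cluster must visit every layer, so it dominates an independent growth process on a binary tree. This estimate needs no subcriticality, which is why it applies at the critical point.

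The remaining steps adapt known arguments:

- the separation recursion of [Ke2], in a form close to that of [Ga];
- the sprinkling of [BT];
- the volume argument of [BCKS];
- the contraction scheme of [Ke1, BS].

### 1.5. Organization of the paper

Section 2 contains estimates on the loop measure, and Section 3 proves the main estimate. Theorems 1.1, 1.3, 1.4 and 1.5 are proved in Sections 4, 5, 6 and 7 respectively.

## 2. Preliminaries

### 2.1. Basic notation

An *object* is a loop or an edge, and we identify it with the graph it traces. Set $\nu(\ell):=\alpha\mu(\ell)$ for loops and $\nu(e):=-\log(1-p)$ for edges. Declare each object *present* with probability $1-e^{-\nu(\cdot)}$, independently. The union of the present objects has law $\mathbb P$.

The Harris–FKG and BK inequalities [Gr] apply to this product measure, and $\circ$ denotes occurrence on disjoint sets of objects. The objects meeting a finite set have finite total mass. Hence the probability of an event determined by them is continuous in $(\alpha,p)$.

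The *cluster of $X$* in a graph consists of $X$ and all vertices connected to $X$. A cluster *holds* a loop if that loop is present and meets the cluster. For a family $\mathcal S$ of objects, $\nu(\mathcal S;K)$ is the mass of the members of $\mathcal S$ that meet $K$. We write $\mu(K,K')$ for the $\mu$-mass of the loops meeting both $K$ and $K'$. A *dyadic* number is one of $1,2,4,\dots$

### 2.2. Loops meeting two sets

Let $(S_t)$ be simple random walk, with law $P_x$, Green's function $G$ and entrance times $H_K$. For finite $K$, let $e_K$ be the equilibrium measure and $\mathrm{cap}(K)$ its total mass. We use Harnack's inequality and the following facts [LL]:
$$G(x,y)\asymp(1+|x-y|)^{-1},\qquad P_x(H_K<\infty)=\sum_yG(x,y)e_K(y),\qquad \mathrm{cap}(B(r))\asymp r\quad(r\ge1).$$
Moreover, $1/\mathrm{cap}(K)$ is the minimum of the energy $\sum_{x,y}m(x)m(y)G(x,y)$ over probability measures $m$ on $K$.

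For $K\not\ni0$ put $h(K):=E_0[\,|S_{H_K}|^{-1};H_K<\infty]$.

**Lemma 2.1.** *If $s\ge1$, $K\subset B(s)$ and $K'\subset B(2s)^c$, then $\mu(K,K')\asymp\mathrm{cap}(K)\,h(K')$.*

*Proof.* For $x,x'\in K$ let
$$Q(x,x'):=\sum_{y\in K'}P_x(S_{H_{K'}}=y)\,P_y(S_{H_K}=x').$$
Cutting loops into excursions gives $\mu(K,K')=\sum_{k\ge1}k^{-1}\operatorname{tr}Q^k$; see [CS, Claim 1 and the proof of Lemma 2.7].

Let $v(x')$ be the sum defining $Q(x,x')$ with $x$ replaced by $0$. Harnack's inequality gives $Q(x,x')\asymp v(x')$, and $\sum_{x'}v(x')\asymp\mathrm{cap}(K)h(K')$. By transience, the row sums of $Q$ are at most $1-c$. Therefore $\operatorname{tr}Q\asymp\sum v$ and $\operatorname{tr}Q^k\lesssim(1-c)^{k-1}\sum v$. ∎

In particular,
$$\mu(B(s),B(t)^c)\asymp s/t\quad(t\ge2s),\qquad \rho(s,t)\gtrsim s/t\quad(t\ge s).\tag{2.1}$$

### 2.3. Thick loops

For dyadic $r$, an *$r$-loop* is a loop $\ell$ such that:

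- its length lies in $[400r^2,1600r^2)$;
- it is contained in $B_{\ell_0}(10r)$;
- its *core* $\ell\cap B_{\ell_0}(r)$ has capacity at least $c_0r$.

We call such a loop *thick of scale $r$*. A loop has at most one scale. The absolute constant $c_0$ is chosen in the next proof, small enough that also $\mathrm{cap}(\{0\})\ge c_0$ and $\mathrm{cap}(B(r))\ge c_0r$.

**Lemma 2.2.** *The $r$-loops with a given root have $\mu$-mass $\lesssim r^{-3}$. For $K,K'\subset B_y(5r)$, the $r$-loops rooted in $B_y(r)$ that meet both $K$ and $K'$ have $\mu$-mass $\gtrsim r^{-2}\mathrm{cap}(K)\,\mathrm{cap}(K')$.*

*Proof.* The first claim follows from $P_x(S_n=x)\lesssim n^{-3/2}$.

For the second, fix $x\in B_y(r)$ and let $T$ be the exit time from $B_x(10r)$. The standard lower bound for the killed heat kernel gives
$$P_z(S_t=z',\,T>t)\gtrsim r^{-3}\tag{2.2}$$
for $z,z'\in B_x(6r)$ and $50r^2\le t\le1600r^2$ of the appropriate parity.

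With probability at least $c$, the walk from $x$ stays in $B_x(r)$ for $r^2$ steps. The empirical measure of the first $r^2$ steps has expected energy
$$\lesssim r^{-4}\sum_{s,t\le r^2}(1+|s-t|)^{-1/2}\lesssim r^{-1}.$$
By Markov's inequality, for small $c_0$ there is probability at least $c/2$ that the walk stays in $B_x(r)$ and that its range has capacity at least $c_0r$.

Next, start from any $z\in B_x(6r)$ and put $U:=\sum_{t\le100r^2,\,t<T}e_K(S_t)$. By (2.2), $E_zU\gtrsim\mathrm{cap}(K)/r$. Since $Ge_K\le1$, the strong Markov property shows that $E_zU$ is at most the probability of hitting $K$ by time $100r^2$ and before $T$. The same bound holds for $K'$.

We concatenate the initial $r^2$ steps, a visit to $K$ and a visit to $K'$. This uses at most $201r^2$ steps. For each even $n\in[400r^2,1600r^2)$, the walk then returns to $x$ at time $n<T$ with probability $\gtrsim r^{-3}$, by (2.2). Multiplying by $1/n$ and summing over $n$ and $x$ completes the proof. ∎

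Taking $K'=B_y(5r)$, we obtain $c_1\in(0,1]$ such that, for $r'\le r$,
$$K\subset B_y(5r),\ \ \mathrm{cap}(K)\ge c_0r'\quad\Longrightarrow\quad\nu(r\text{-loops rooted in }B_y(r);K)\ge c_1r'/r.\tag{2.3}$$
We choose $c_1$ so that (2.3) remains true when $\nu$ is halved.

## 3. Crossing clusters hold thick loops

In this section $\Gamma$ is an arbitrary deterministic subgraph of $\mathbb Z^3$, and no constant depends on it. By conditioning, $\Gamma$ may include any objects other than those being sampled. All statements remain valid if the masses of some thick loops are halved, since (2.3) is the only lower bound on $\nu$ that we use.

**Lemma 3.1.** *Let $(\mathcal S_i)$ be finitely many disjoint finite families of loops. Let $\mathcal C$ be the cluster of a set $X$ in the union of $\Gamma$ with the present loops of these families.*

1. *There is a coupling with independent exponential variables $(E_i)$ of mean one such that, for each $i$, the inequality $\nu(\mathcal S_i;\mathcal C)\ge E_i$ implies that $\mathcal C$ holds a loop of $\mathcal S_i$.*
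2. *For each $i$ and $t>0$,*
$$\mathbb P(\nu(\mathcal S_i;\mathcal C)\ge t)\le(1-e^{-t})^{-1}\,\mathbb P(\mathcal C\text{ holds a loop of }\mathcal S_i).\tag{3.1}$$

*Proof.* Order the loops, and start from the cluster of $X$ in $\Gamma$. Repeatedly examine the first unexamined loop $\ell$ that meets the current cluster, enlarging the cluster if $\ell$ is present.

Suppose that $\ell\in\mathcal S_i$ and that no present loop of $\mathcal S_i$ has yet been found. Let $t_i$ be the mass of the loops of $\mathcal S_i$ examined so far, and declare $\ell$ present exactly when $E_i\le t_i+\nu(\ell)$. In all other cases, including for loops that are never examined, use an independent coin.

By lack of memory, each loop is present with conditional probability $1-e^{-\nu(\ell)}$ given the previous outcomes. So this is a coupling. The final cluster is $\mathcal C$, and every loop meeting it has been examined. If no present loop of $\mathcal S_i$ was found, then $E_i>\nu(\mathcal S_i;\mathcal C)$. This proves Item 1.

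For Item 2, condition on the other families. Let $\mathcal C'$ be the cluster obtained without $\mathcal S_i$, and set $m:=\nu(\mathcal S_i;\mathcal C')$. With probability $1-e^{-m}$, the cluster $\mathcal C$ holds a loop of $\mathcal S_i$, and otherwise $\mathcal C=\mathcal C'$. If $m\ge t$, the conditional probability on the right of (3.1) is at least $1-e^{-t}$. If $m<t$, the event on the left is contained in the event on the right. ∎

For integers $s\ge0$ and $w\ge1$, let $A(s,w):=\{x:s<|x|<s+w\}$. A set *crosses* this shell if it meets $\partial B(k)$ for every integer $k\in[s,s+w]$.

**Proposition 3.2.** *Let $A=A(s,w)$ and let $r$ be dyadic. Let $\mathcal C$ be the cluster of a set $X$ in the union of $\Gamma$ with the present thick loops of scale at most $r$ contained in $A$. Then*
$$\mathbb P(\mathcal C\text{ crosses }A\text{ and holds no }r\text{-loop contained in }A)\le Ce^{-cw/r}.$$

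*Proof.* Choose at least $w/(4r)-7$ disjoint intervals of $4r$ integers inside $(s+10r,\,s+w-10r)$, and call them the top intervals. Bisect them repeatedly, so that an interval of *level $j\ge0$* has $4\cdot2^j$ integers.

For $I$ of level $j$, let $\mathcal S_I$ be the family of $2^j$-loops whose root has norm in $I$. These families are finite, disjoint and contained in $A$. Condition on all other loops, and take the variables $(E_I)$ from Lemma 3.1.

*The growth process.* We define variables $W_I^-$ and $W_I$ from $(E_I)$ alone. At level $0$ put $W_I^-:=1$. At higher levels, let $W_I^-$ be the larger of the values of $W$ on the two halves of $I$. Call an interval $I$ of level $j$ *active* if
$$E_I\le c_12^{-j}W_I^-.$$
Put $W_I:=2^j$ if $I$ is active, and $W_I:=W_I^-$ otherwise.

*Domination.* Suppose that $\mathcal C$ crosses $A$. We claim that for every $I$:

- (a) $\mathcal C$ contains a set of capacity at least $c_0W_I$ lying in $B_x(W_I)$, for some $x$ with $|x|\in I$;
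- (b) if $I$ is active, then $\mathcal C$ holds a loop of $\mathcal S_I$.

We use induction on the level $j$. Statement (a) holds with $W_I^-$ in place of $W_I$. At level $0$ this is because $\mathcal C$ has a vertex with norm in $I$, and at higher levels it is the induction hypothesis.

Let $K\subset B_x(W_I^-)$ be the resulting set. Choose $y$ with $|y-x|\le2^{j+1}$ and $|y|=\min I+2^{j+1}$. Then all vertices of $B_y(2^j)$ have norm in $I$, and $K\subset B_y(5\cdot2^j)$. By (2.3),
$$\nu(\mathcal S_I;\mathcal C)\ge c_12^{-j}W_I^-.$$
Lemma 3.1 now gives (b). If $I$ is active, the core of the loop provided by (b) gives (a). If $I$ is not active, $K$ itself gives (a).

*Density of active intervals.* Let $q_j$ be the probability that an interval $I$ of level $j$ is active. Then
$$q_j\ge\tfrac12c_12^{-j}\,\mathbb EW_I^-\ge\tfrac12c_12^{-j}.$$
For $i<j$, the $2^{j-i}$ subintervals of level $i$ are active independently of one another. If one of them is active, then $W_I^-\ge2^i$. Consequently,
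$$\mathbb EW_I^-\ge\frac12\sum_{i<j}2^i\,\mathbb P(W_I^-\ge2^i)\ge\frac14\sum_{i<j}2^i\min(1,2^{j-i}q_i),$$
and so
$$q_j\ge\frac{c_1}8\sum_{i<j}\min(2^{i-j},q_i).\tag{3.2}$$

Set $m:=\lceil8/c_1\rceil$ and $q:=\frac12c_12^{-m}$. We have $q_j\ge q$ for $j\le m$. For $j>m$, induction shows that each of the last $m$ terms of the sum in (3.2) is at least $q$. Hence $q_j\ge q$ for every $j$.

By (b), on the event in the proposition no top interval is active. These intervals are active independently, so the probability is at most $(1-q)^{w/(4r)-7}$. ∎

We next treat all clusters simultaneously.

**Proposition 3.3.** *Let $A=A(w,w)$ and let $r$ be dyadic. Consider the union of $\Gamma$ with the present thick loops contained in $A$.*

1. *With probability at least $1-Ce^{-cw/r}$, every component crossing $A$ holds an $r$-loop contained in $A$.*
2. *The probability that at least $k$ components cross $A$ is at most $Ce^{-ck^{1/3}}$.*

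*Proof.* We may assume $r\le w$. All thick loops in this proof are understood to be contained in $A$.

Suppose that a crossing component holds no $r$-loop. If it holds a thick loop of smaller scale, let $r'<r$ be the largest such scale. Then it holds an $r'$-loop $\ell$ and no $2r'$-loop.

For a fixed $\ell$, condition on its presence by adding it to $\Gamma$, and apply Proposition 3.2 with $X=\ell$ at scale $2r'$. By Lemma 2.2, the $r'$-loops have total mass $\lesssim(w/r')^3$. So the total contribution of the scale $r'$ is $\lesssim(w/r')^3e^{-cw/r'}$.

If instead the component holds no thick loop of scale at most $r$, apply Proposition 3.2 at scale $1$ to each vertex of $\partial B(w)$. This contributes $\lesssim w^2e^{-cw}$. Summing over dyadic $r'<r$ proves Item 1.

For Item 2, we may assume that $k$ is large. We may also assume $k\lesssim w^2$, since every crossing component meets $\partial B(w)$. Choose a dyadic $r$ with $w/r\asymp k^{1/3}$ such that the $r$-loops have total mass at most $k/10$. The probability that $k$ of them are present is at most $e^{-k}$. Distinct components hold distinct loops, so Item 1 gives the result. ∎

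## 4. Quasi-multiplicativity

### 4.1. Proof of the lower bound

The next proposition contains (1.1): take $\Gamma$ to be the set of edges within $Z$ that are opened by objects not contained in $A$.

**Proposition 4.1.** *Let $A:=B(4N)\setminus B(N)$. Give the objects not contained in $A$ arbitrary independent states, and let $\Gamma$ be a graph that is an increasing function of these states. In the union of $\Gamma$ with the present objects contained in $A$, for all $X\subset B(N)$ and $Y\subset B(4N)^c$,*
$$\mathbb P(X\leftrightarrow Y)\gtrsim\mathbb P(X\leftrightarrow\partial B(2N))\,\mathbb P(Y\leftrightarrow\partial B(2N)).$$

*Proof.* For bounded $N$, loops of length two open all edges within $\partial B(2N)$ with probability at least $c$, and the FKG inequality gives the claim. We therefore assume that $N$ is large.

Fix a dyadic $R\in(N/200,N/100]$ and a vertex $y_0\in\partial B(2N)$. Let $\mathcal G$ be the family of $2R$-loops rooted in $B_{y_0}(2R)$. All their vertices have norm in $(7N/4,9N/4)$. Write $\mathbb P^\circ$ for the law obtained by deleting $\mathcal G$.

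*Step 1: acquiring a macroscopic loop.* Let $J$ be the set of integers in $[5N/4,7N/4]$. For dyadic $r\le R$, let $\mathsf F_r$ be the event that the cluster of $X$ holds an $r$-loop whose root has norm in $J$.

If $|x|\in J$ and $r\le R$, there is a vertex $y$ within distance $r$ of $x$ such that all vertices of $B_y(r)$ have norm in $J$. So (2.3) and (3.1) give a constant $C_1$ with
$$\mathbb P^\circ(X\leftrightarrow\partial B(\min J))\le C_1\mathbb P^\circ(\mathsf F_1),\qquad\mathbb P^\circ(\mathsf F_r)\le C_1\mathbb P^\circ(\mathsf F_{2r})\quad(r<R).\tag{4.1}$$

Choose an integer $M\ge100$ such that the bound in Proposition 3.2 is at most $1/(2C_1)$ when $w/r=M$. Set
$$t_k:=\min J+M(2^k-1),\qquad f_k:=\mathbb P^\circ(X\leftrightarrow\partial B(t_k)).$$
Let $m$ be the largest integer with $t_{m+1}\le7N/4$. Then $cR\le2^m\le R$.

The event $\{X\leftrightarrow\partial B(t_k)\}$ does not depend on the objects contained in $A(t_k,M2^k)$. Condition on everything except the thick loops of scale at most $2^k$ in this shell. Proposition 3.2 yields
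$$f_{k+1}\le\mathbb P^\circ(\mathsf F_{2^k})+f_k/(2C_1)\qquad(0\le k\le m).$$
By (4.1) and induction, $f_{k+1}\le2\mathbb P^\circ(\mathsf F_{2^k})$. Since $\mathcal G$ is disjoint from $B(7N/4)$, a bounded number of further applications of (4.1) gives
$$\mathbb P(X\leftrightarrow\partial B(2N))\le f_{m+1}\lesssim\mathbb P^\circ(\mathsf F_R).$$

*Step 2: moving the loop.* For $5N/4\le|y|\le11N/4$, let $\mathsf F^y(X)$ be the event that the cluster of $X$ holds an $R$-loop rooted in $B_y(R)$. By (2.3) and (3.1),
$$\mathbb P^\circ(\mathsf F^y(X))\lesssim\mathbb P^\circ(\mathsf F^{y'}(X))\qquad\text{whenever }|y-y'|\le R.$$
The event $\mathsf F_R$ is covered by boundedly many events $\mathsf F^y(X)$, and each $y$ is joined to $y_0$ by boundedly many such steps. Hence
$$\mathbb P(X\leftrightarrow\partial B(2N))\lesssim\mathbb P^\circ(\mathsf F^{y_0}(X)).$$
The same inequality holds for $Y$. To prove it, take $J$ to be the set of integers in $[9N/4,11N/4]$ and put $t_k:=\max J-M(2^k-1)$, so that the shells proceed inwards.

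*Step 3: gluing.* The events $\mathsf F^{y_0}(X)$ and $\mathsf F^{y_0}(Y)$ are increasing, so they are positively correlated under $\mathbb P^\circ$. When both occur, each of the two clusters contains a subset of $B_{y_0}(2R)$ with capacity at least $c_0R$. We now sample $\mathcal G$. By Lemma 2.2, a present loop of $\mathcal G$ meets both subsets with probability at least $c$. ∎

### 4.2. Two-sided bounds

We allow boundary data of the following kind.

- An *inner datum* $\sigma$ of radius $n\ge1$ is a nonempty set $X\subset B(n)$, together with prescribed states for some objects contained in $B(n)$.
- An *outer datum* $\zeta$ of radius $N\ge8n$ is a nonempty set $Y\subset B(N)^c$, together with prescribed states for some objects disjoint from $B(N)$.

Let $u=u(\sigma,\zeta)>0$ be the probability of $X\leftrightarrow Y$ with both data imposed. Let $a(r)$ be the probability of $X\leftrightarrow\partial B(r)$ with $\sigma$ imposed, and $b(r)$ the probability of $Y\leftrightarrow\partial B(r)$ with $\zeta$ imposed. For $n\le r\le N$, imposing the other datum as well changes neither $a(r)$ nor $b(r)$.

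Let $K_X(r)$ be the cluster of $X$ formed by the objects contained in $B(r)$. Let $K_Y(r)$ be the cluster of $Y$ formed by the objects disjoint from $B(r)$.

By Lemma 2.1, the loops meeting both $K_X(r)$ and $B(2r)^c$ have mass $\asymp\mathrm{cap}(K_X(r))/r\lesssim1$. Their states are independent of $K_X(r)$, and the presence of any one of them implies $X\leftrightarrow\partial B(r)$. The same reasoning applies to the loops meeting both $K_Y(r)$ and $B(r/2)$. Therefore, for $2n\le r\le N$,
$$\mathbb E\,\mathrm{cap}(K_X(r))\lesssim r\,a(r),\qquad\mathbb E\,h(K_Y(r))\lesssim b(r)/r.\tag{4.2}$$

**Proposition 4.2.** *We have $a(2r)\asymp a(r)$ for $r\ge2n$, and $b(2r)\asymp b(r)$ for $1\le r\le N/4$. Moreover,*
$$u\asymp a(r)b(r)\qquad(2n\le r\le N/4),\tag{4.3}$$
$$a(t)\asymp a(r)\rho(r,t)\qquad(r\ge2n,\ t\ge5r).\tag{4.4}$$

*Proof.* Put $k:=\lfloor r/2\rfloor$. Proposition 4.1 and (2.1) give
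$$a(2r)\ge a(8k)\gtrsim a(2k)\rho(2k,8k)\gtrsim a(r),\qquad b(r)\gtrsim\rho(r,2r)\,b(2r)\gtrsim b(2r).$$
The reverse bounds hold by monotonicity. Proposition 4.1 also gives $u\gtrsim a(2k)b(2k)\gtrsim a(r)b(r)$.

For the upper bound in (4.3), take a chain $\ell^1,\dots,\ell^m$ of distinct present objects leading from $X$ to $Y$. Let $\ell^i$ be the first one not contained in $B(r)$, and let $\ell^j$ be the last one meeting $B(2r)$. Then $i\le j$.

If $i<j$, the event $\{X\leftrightarrow\partial B(r)\}\circ\{Y\leftrightarrow\partial B(2r)\}$ occurs. If $i=j$, a present loop meets both $K_X(r)$ and $K_Y(2r)$. These two sets are independent of each other and of the loops meeting both $B(r)$ and $B(2r)^c$. By the BK inequality, Lemma 2.1 and (4.2),
$$u\le a(r)b(2r)+\alpha\,\mathbb E\,\mu\big(K_X(r),K_Y(2r)\big)\lesssim a(r)b(2r)\lesssim a(r)b(r).$$
Finally, (4.4) is (4.3) with $Y=\partial B(t)$. ∎

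Taking $r=2n$ in (4.3) completes the proof of Theorem 1.1.

The following is a version, between two scales, of the one-arm lower bound of [CS].

**Lemma 4.3.** *For all parameters and all $1\le n\le N$, we have $\rho(n,N)\gtrsim(n/N)^{1-c}$.*

*Proof.* Let $2^i\le n<2^{i+1}$. Start with the set $K_i:=B(2^i)$ and the value $W_i:=2^i$. For $j>i$, reveal the $2^j$-loops rooted in $B(2^j)$. If a present one meets $K_{j-1}$, let $K_j$ be its core and put $W_j:=2^j$. Otherwise keep the previous set and value.

We always have $K_j\subset B(2^{j+1})$ and $\mathrm{cap}(K_j)\ge c_0W_j$. By (2.3), the conditional probability that $W_j=2^j$ is at least $\frac12c_12^{-j}W_{j-1}$. On this event $W$ increases by at least $2^{j-1}$. Hence $\mathbb EW_j\ge(1+c_1/4)\,\mathbb EW_{j-1}$, and
$$\mathbb P(W_j=2^j)\gtrsim2^{i-j}(1+c_1/4)^{j-i}.$$
A set of capacity $c_02^j$ is not contained in $B(N)$ once $2^j\ge CN$. Taking the first such $j$ proves the lemma. ∎

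## 5. Crossing probabilities at criticality

**Proposition 5.1.** *There is $\kappa>0$ such that, for every $N\ge1$, the inequality $\rho(N,2N)>1-2\kappa$ implies $\mathbb P(B(N)\leftrightarrow\infty)\ge\frac12$.*

*Proof.* We first choose a large $M$, a power of $16$. We then choose $N_0$ in terms of $M$, and finally $\kappa$.

If $N\le N_0$, the event that no present object meets $B(N)$ shows that
$$1-\rho(N,2N)\ge e^{-CN_0^3}(1-p)^{CN_0^3}.$$
For small $\kappa$, the hypothesis then forces $p$ to be so close to $1$ that the Bernoulli edges alone give the conclusion.

Now let $N>N_0$. Choose a dyadic $r$ with $n:=Mr\in(N/40,N/20]$. We take $N_0$ large enough that $r\ge8M$. Split each $r$-loop into two independent copies of half the mass, an ordinary copy and a *reserve* copy. Let $\omega$ be the union of the present objects that have diameter at most $N$ and are not reserve copies.

*Step 1: every small box has a long arm.* By Lemma 2.2 and (2.1), the objects omitted from $\omega$ that meet $B(2N)$ have total mass at most $CM^3$. Hence
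$$\mathbb P\big(B(N)\not\leftrightarrow\partial B(2N)\text{ in }\omega\big)\le2\kappa\,e^{CM^3}.$$
Let $\mathsf U_z$ be the event that $B_z(r/8)\leftrightarrow\partial B_z(10n)$ in $\omega$. Cover $B(N)$ by at most $CM^3$ boxes $B_z(r/8)$. If all the corresponding events $\mathsf U_z$ fail, there is no crossing in $\omega$. By the FKG inequality and translation invariance,
$$\mathbb P(\mathsf U_0^c)^{CM^3}\le2\kappa\,e^{CM^3}.$$
We may therefore choose $\kappa$ so that $\mathbb P(\mathsf U_z^c)\le M^{-4}$.

*Step 2: local uniqueness.* Let $H$ be the restriction of $\omega$ to $B(20n)$. Let $\mathfrak C$ be the set of components of $H$ that meet $B(5n)$ and have diameter at least $2n$. Call a component *spanning* if it meets both $B(2n)$ and $\partial B(4n)$. Put $\mathbb G:=\frac r8\mathbb Z^3\cap B(5n)$.

The following three statements hold with probability tending to $1$ as $M\to\infty$, uniformly in $N$ and in the parameters.

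- (i) $\mathsf U_z$ occurs for every $z\in\mathbb G$.
- (ii) $|\mathfrak C|\le M^{1/4}$.
- (iii) For every $z\in\mathbb G$, each member of $\mathfrak C$ that meets $B_z(r)$ contains a subset of $B_z(2r)$ with capacity at least $c_0rM^{-1/4}$.

Statement (i) follows from Step 1, since $|\mathbb G|\lesssim M^3$. Every member of $\mathfrak C$ crosses one of boundedly many translates of $A(n/4,n/4)$, so (ii) follows from Proposition 3.3(2). Statement (iii) follows from Proposition 3.3(1), applied to the shells $z+A(r,r)$ at scale $rM^{-1/4}$.

Condition on $\omega$ satisfying (i)–(iii). Partition $\mathfrak C$ into two parts, each containing a spanning component, and let $D_1,D_2$ be their unions. By (i), every vertex of $B(4n)$ is within distance $r/4$ of $D_1\cup D_2$.

For each integer $k\in[2n,4n]$, the connected set $\partial B(k)$ meets both $D_1$ and $D_2$. So it contains a vertex within distance $r/4+1$ of both. Let $z\in\mathbb G$ be within distance $r/8$ of this vertex. Then $D_1$ and $D_2$ both meet $B_z(r)$. By (iii) and Lemma 2.2, the reserve loops rooted in $B_z(r)$ that meet both $D_1$ and $D_2$ have mass $\gtrsim M^{-1/2}$.

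Taking $k=2n,2n+4r,\dots,4n$ gives at least $M/2$ disjoint boxes $B_z(r)$. Hence the probability that no present reserve loop rooted in $B(5n)$ meets both $D_1$ and $D_2$ is at most $e^{-cM^{1/2}}$. By (ii), there are at most $2^{M^{1/4}}$ partitions. We conclude that, with probability tending to $1$, these reserve loops join all spanning components of $H$ into a single cluster.

*Step 3: renormalization.* Call the origin *good* if this last event and $\mathsf U_0$ both occur. Define good sites $v\in n\mathbb Z^3$ by translation. Goodness of $v$ depends only on objects of diameter at most $40n$ that meet $B_v(20n)$. So the good sites form a finitely dependent field on $n\mathbb Z^3$, whose range does not depend on $M$.

If $v$ and $v'$ are adjacent good sites, the paths provided by $\mathsf U_v$ and $\mathsf U_{v'}$ both run from $B_{v'}(2n)$ to $\partial B_{v'}(4n)$. They therefore belong to the same open cluster. For large $M$, a Peierls argument shows that the origin lies on an infinite path of good sites with probability at least $\frac12$. On that event, $B(N)\leftrightarrow\infty$. ∎

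*Proof of Theorem 1.3.* If $\theta>0$, ergodicity gives $\rho(N,2N)\ge\mathbb P(B(N)\leftrightarrow\infty)\to1$, so $L<\infty$. Conversely, $L<\infty$ implies $\theta>0$ by Proposition 5.1. The condition $L<\infty$ is open, since each $\rho(N,2N)$ is continuous in the parameters. The lower bounds on $\rho$ are (2.1) and Lemma 4.3.

For the upper bound in (1.2), fix $N\le L$ and set $\rho(n,N):=1$ for $n\ge N$. We prove by downward induction on $n$ that $\rho(n,N)\le(2n/N)^\gamma$, for a small constant $\gamma>0$. This is trivial when $2n\ge N$.

Otherwise, reveal the objects meeting $B(2n)$. They determine the event $\mathsf X:=\{B(n)\leftrightarrow\partial B(2n)\}$, which has probability at most $1-\kappa$. Let $T\ge1$ be the least integer such that all the present revealed objects lie in $B(2^Tn)$. By (2.1), $\mathbb P(T>t)\lesssim2^{-t}$.

If $2^Tn<N$, a connection from $B(2^Tn)$ to $\partial B(N)$ must be made by unrevealed objects. The induction hypothesis therefore gives
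$$\rho(n,N)\le(2n/N)^\gamma\,\mathbb E[\mathbf 1_{\mathsf X}2^{\gamma T}]\le(2n/N)^\gamma\big(1-\kappa+\mathbb E[2^{\gamma T}-1]\big).$$
The last factor is at most $1$ for small $\gamma$, which completes the induction.

Finally, suppose that $L<\infty$. Clearly $\theta\le\pi(L)$. For $t>4L$, Propositions 4.1, 4.2 and 5.1 give $\pi(t)\gtrsim\pi(2L)\rho(2L,t)\gtrsim\pi(L)$. Letting $t\to\infty$ finishes the proof. ∎

## 6. Hyperscaling

*Proof of Theorem 1.4.* Item 1 is Proposition 3.3(2).

For Item 2, let $X\subset B(N)$, $|x|\ge16N$ and $r:=\lfloor|x|/8\rfloor$. Proposition 4.2 with $Y=\{x\}$ gives
$$\mathbb P(X\leftrightarrow x)\asymp\mathbb P(X\leftrightarrow\partial B(|x|))\,\mathbb P(x\leftrightarrow B(r)).$$
The last factor is at most $\pi(|x|-r)\asymp\pi(|x|)$. By Proposition 4.1 centered at $x$, it is also
$$\gtrsim\pi(2r)\,\mathbb P(B(r)\leftrightarrow B_x(2r))\gtrsim\pi(|x|),$$
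since $\mu(B(r),B_x(2r))\gtrsim1$ by Lemma 2.1. This proves the general statement. Taking $X=\{0\}$ gives the two-point estimate for $|x|\ge16$. For smaller $|x|$ both sides are of order one.

For Item 3, Proposition 4.2 and (2.1) show that
$$\pi(k)\lesssim(N/k)\,\pi(N)\qquad(1\le k\le N).\tag{6.1}$$
Together with Item 2, this gives
$$\sum_{x\in B(2N)}\mathbb P(0\leftrightarrow x)\lesssim N^3\pi(N)^2.\tag{6.2}$$
Hence $\mathbb E\sum_{\mathcal C}|\mathcal C\cap B(N)|^2\lesssim V(N)^2$, which bounds the expected maximum from above. Markov's inequality and (6.2) also give
$$\mathbb P(|\mathcal C(0)|\ge V(N))\le\pi(N)+V(N)^{-1}\,\mathbb E|\mathcal C(0)\cap B(N)|\lesssim\pi(N).$$

For the lower bounds, let $U$ be the number of vertices of $B(N)$ connected to $\partial B(2N)$. Then $\mathbb EU\asymp V(N)$. Two such vertices are either connected to each other or connected disjointly to $\partial B(2N)$. By the BK inequality and (6.2),
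$$\mathbb EU^2\le(\mathbb EU)^2+\sum_{x,y\in B(N)}\mathbb P(x\leftrightarrow y)\lesssim V(N)^2.$$
The Paley–Zygmund inequality gives $\mathbb P(U\ge cV(N))\ge c$. By Item 1, with probability at least $c/2$ this event occurs and these vertices lie in a bounded number of clusters. On that event, some cluster has at least $c'V(N)$ vertices in $B(N)$.

This proves the lower bound on the expected maximum. It also gives
$$|B(N)|\;\mathbb P(|\mathcal C(0)|\ge c'V(N))=\mathbb E\,\#\{x\in B(N):|\mathcal C(x)|\ge c'V(N)\}\gtrsim V(N).$$
Finally, (6.1) implies $V(kN)\gtrsim k^2V(N)$. Applying the last display at scale $kN$, for a large constant $k$, removes the factor $c'$. ∎

## 7. The incipient infinite cluster

We use the notation of Section 4.2. The first step shows that conditioning on a connection does not make long loops likely.

**Lemma 7.1.** *Let $r\ge2n$ and $5r\le t\le N/4$. With both data imposed,*
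$$\mathbb P\big(X\leftrightarrow Y,\text{ and a present loop meets }B(r)\text{ and }B(t)^c\big)\lesssim(r/t)^c\,u.$$

*Proof.* Sum over the loops $\ell$ meeting both $B(r)$ and $B(t)^c$. Given that $\ell$ is present, the event $X\leftrightarrow Y$ either occurs without $\ell$, or implies $\{X\leftrightarrow\ell\}\circ\{Y\leftrightarrow\ell\}$ without $\ell$. By (2.1) and the BK inequality, the probability in question is at most
$$C(r/t)\,u+\sum_\ell\nu(\ell)\,\mathbb P(X\leftrightarrow\ell)\,\mathbb P(Y\leftrightarrow\ell).$$

Define $K:=B(r)$ if $X\leftrightarrow\partial B(r)$, and $K:=K_X(r)$ otherwise. Define $K':=B(t)^c$ if $Y\leftrightarrow\partial B(t)$, and $K':=K_Y(t)$ otherwise. For the loops in the sum, $X\leftrightarrow\ell$ implies that $\ell$ meets $K$, and $Y\leftrightarrow\ell$ implies that $\ell$ meets $K'$.

Apply Lemma 2.1 to independent copies of $K$ and $K'$. By (4.2), the sum is
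$$\lesssim\mathbb E\,\mathrm{cap}(K)\;\mathbb E\,h(K')\lesssim(r/t)\,a(r)b(t).$$
On the other hand, Proposition 4.2 and Lemma 4.3 give
$$u\asymp a(r)\rho(r,t)b(t)\gtrsim(r/t)^{1-c}a(r)b(t).$$
Comparing the last two displays proves the lemma. ∎

**Proposition 7.2.** *For every $\varepsilon>0$ there is $\Lambda=\Lambda(\varepsilon,\alpha_0)\ge8$ with the following property. Suppose that $\Lambda n\le L$. Then, for all inner data $\sigma,\sigma'$ of radius $n$ and all outer data $\zeta,\zeta'$ of radius $\Lambda n$,*
$$\frac{u(\sigma,\zeta)}{u(\sigma',\zeta)}\le(1+\varepsilon)\,\frac{u(\sigma,\zeta')}{u(\sigma',\zeta')}.$$

*Proof.* Fix a small $\varepsilon'>0$ and integers $M,M'\ge5$, to be chosen below. Given $r_0\ge8n$, put $r_1:=Mr_0$, $r_2:=M'r_1$ and $r_3:=Mr_2$. Assume that $r_3\le L$, and let $\zeta$ be an outer datum of radius $8r_3$.

Call an object *inner* if it meets $B(r_0)$, *outer* if it meets $B(r_3)^c$, and *middle* otherwise. Call it *long* if it is inner and leaves $B(r_1)$, or if it is outer and meets $B(r_2)$. Let $\chi$ be the configuration of the middle objects. Call a component of $\chi$ *traversing* if it meets both $B(r_1)$ and $B(r_2)^c$.

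*Step 1: discarding exceptional configurations.* By Lemma 7.1, for large $M$ the probability that $X\leftrightarrow Y$ and some long object is present is at most $\varepsilon'u/2$.

Suppose next that $X\leftrightarrow Y$, that no long object is present, and that there are two traversing components. Then $X\leftrightarrow\partial B(r_0)$ through inner objects that are not long. Likewise $Y\leftrightarrow\partial B(r_3)$ through outer objects that are not long. By independence and the BK inequality, this event has probability at most
$$a(r_0)\,b(r_3)\,\rho(r_1,r_2)^2.$$
By (4.3), (4.4) and (2.1), we have $u\gtrsim M^{-2}a(r_0)b(r_3)\rho(r_1,r_2)$. By (1.2), we can therefore choose $M'$ so that the last display is at most $\varepsilon'u/2$.

*Step 2: a transfer formula.* Suppose that $\chi$ has exactly one traversing component $\mathcal C_\chi$. We associate two data with it.

- $\zeta_\chi$ is the outer datum of radius $r_0$ with set $\mathcal C_\chi$, with middle objects given by $\chi$, and with all other objects disjoint from $B(r_0)$ absent.
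- $\sigma_\chi$ is the inner datum of radius $r_3$ with set $\mathcal C_\chi$, with middle objects given by $\chi$, and with all other objects contained in $B(r_3)$ absent.

Summing over the countably many such $\chi$, we claim that
$$(1-\varepsilon')\,u(\sigma,\zeta)\le\sum_\chi\mathbb P(\chi)\,u(\sigma,\zeta_\chi)\,u(\sigma_\chi,\zeta)\le u(\sigma,\zeta).\tag{7.1}$$

Given $\chi$, the factor $u(\sigma,\zeta_\chi)$ is the probability that $X\leftrightarrow\mathcal C_\chi$ through inner and middle objects. The factor $u(\sigma_\chi,\zeta)$ is the probability that $Y\leftrightarrow\mathcal C_\chi$ through outer and middle objects. These events are increasing and together imply $X\leftrightarrow Y$. So the FKG inequality gives the upper bound.

For the lower bound, suppose that $X\leftrightarrow Y$ and that no long object is present. In a chain of objects from $X$ to $Y$, consider the first outer object and the last inner object preceding it. The objects between them are middle objects, and they lie in a traversing component.

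So a traversing component exists. If it is unique, then $X\leftrightarrow\mathcal C_\chi$ through middle objects and inner objects that are not long. Reversing the chain gives the corresponding statement for $Y$. Given $\chi$, these two events are independent, and their probabilities are at most the two factors in (7.1). Step 1 now gives the lower bound.

*Step 3: contraction.* Put $R(\zeta):=u(\sigma,\zeta)/u(\sigma',\zeta)$. Let $\Delta(N)$ be the oscillation of $R$ over the outer data of radius $N$, and let $R_*$ be its supremum over the outer data of radius $8n$. By (4.3), $R\asymp R_*$ on all these data.

Apply (7.1) to $\sigma$ and to $\sigma'$. Up to a relative error of $2\varepsilon'$, the value $R(\zeta)$ is the average of $R(\zeta_\chi)$ under the probability weights
$$w_\zeta(\chi)\propto\mathbb P(\chi)\,u(\sigma',\zeta_\chi)\,u(\sigma_\chi,\zeta).$$
By (4.3) at radius $2r_3$, the last factor is comparable to a function of $\chi$ times a function of $\zeta$. Thus $w_\zeta\ge c\,w_{\zeta'}$ for any two outer data of radius $8r_3$, where $c$ does not depend on $\varepsilon'$. It follows that
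$$\Delta(8r_3)\le(1-c)\,\Delta(r_0)+4\varepsilon'R_*.$$
Iterating $k$ times from $r_0=8n$ gives
$$\Delta\big(8n(8M^2M')^k\big)\le\big((1-c)^k+4\varepsilon'/c\big)R_*,$$
provided this radius is at most $L$. Taking $\varepsilon'$ small and $k$ large proves the proposition. ∎

*Proof of Theorem 1.5.* Let $\mathsf E$ depend on the edges within $B(m)$, where $m\ge2$, and fix $\varepsilon>0$. Let $\mathsf E_n$ be the event that $\mathsf E$ occurs for the edges opened by objects contained in $B(n)$. By Lemma 7.1 we can fix $n=n(m,\varepsilon,\alpha_0)$ such that
$$\mathbb P(\mathsf E\triangle\mathsf E_n\mid0\leftrightarrow Y)\le\varepsilon\qquad\text{for all nonempty }Y\subset B(8n)^c.$$

Let $\sigma$ range over the inner data of radius $n$ that have $X=\{0\}$ and prescribe the states of all objects contained in $B(n)$. Let $\sigma_0$ be the datum with $X=\{0\}$ that prescribes nothing, and let $\zeta$ be the datum with set $Y$ that prescribes nothing. Then
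$$\mathbb P(\mathsf E_n\mid0\leftrightarrow Y)=\sum_{\sigma\in\mathsf E_n}\mathbb P(\sigma)\,\frac{u(\sigma,\zeta)}{u(\sigma_0,\zeta)}.$$
Let $\Lambda$ be as in Proposition 7.2. Whenever $L\ge\Lambda n$, we obtain
$$\big|\mathbb P(\mathsf E\mid0\leftrightarrow Y)-\mathbb P(\mathsf E\mid0\leftrightarrow Y')\big|\le3\varepsilon\qquad\text{for all nonempty }Y,Y'\subset B(\Lambda n)^c.\tag{7.2}$$
When $\theta=0$ we have $L=\infty$. So (7.2) shows that the first two limits exist and coincide.

Now let $(\alpha,p)$ be critical, and fix $N>\Lambda n$. By Proposition 5.1, $\rho(k,2k)\le1-2\kappa$ for every $k$ at $(\alpha,p)$. By continuity, $L(\alpha',p')\ge\Lambda n$ for all $(\alpha',p')$ close enough to $(\alpha,p)$.

Apply (7.2) at such a point with $\theta(\alpha',p')>0$, taking $Y=\partial B(N)$ and $Y'=\partial B(N')$, and let $N'\to\infty$. This gives
$$\big|\mathbb P_{\alpha',p'}(\mathsf E\mid0\leftrightarrow\infty)-\mathbb P_{\alpha',p'}(\mathsf E\mid0\leftrightarrow\partial B(N))\big|\le3\varepsilon.$$
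The second term is continuous in the parameters. Letting $(\alpha',p')\to(\alpha,p)$, then $N\to\infty$, and finally $\varepsilon\to0$ completes the proof. ∎
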